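# The energy-critical elastic wave equation: global well-posedness, scattering and robust exponential attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The energy-space theory of the semilinear Lamé system in a bounded three-dimensional domain has been limited to nonlinearities of at most cubic growth. We extend it to the energy-critical quintic power. We prove Strichartz estimates for a clamped heterogeneous body, large-data global well-posedness with uniform spacetime bounds, scattering in the whole space and the half-space, and the existence of robust exponential attractors. Below the quintic power there is no upper bound on the Poisson ratio. At the quintic power we assume that it is at most $3/10$.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain. A *medium* is a triple $m=(\rho,\lambda,\mu)\in C^\infty(\overline\Omega)^3$ with $\rho,\mu>0$ and $\lambda+\mu\ge0$ on $\overline\Omega$. Its wave speeds $c_S=\sqrt{\mu/\rho}$ and $c_P=\sqrt{(\lambda+2\mu)/\rho}$ may coincide on part of the body. We fix a set $\mathcal M$ of media that is compact in $C^\infty$. All constants are uniform on $\mathcal M$.

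With $\sigma(u)=\lambda(\operatorname{div}u)I+\mu(\nabla u+\nabla u^\top)$, we study
$$\rho u_{tt}+\alpha u_t-\operatorname{div}\sigma(u)+f(u)=b,\qquad u|_{\partial\Omega}=0. \tag{1.1}$$
Here $u$ is $\mathbb R^3$-valued, $\alpha\ge0$, $b\in L^2(\Omega)$, and
$$f=\nabla F=\gamma|u|^4u+g(u),\quad \gamma\in\{0,1\},\quad g\in C^2,\quad g(0)=0,\quad |Dg(u)|\le C(1+|u|^{p-1}),$$
with $1\le p<5$. We assume dissipativity: for some $c>0$ and all $u\in H_0^1$,
$$\int\sigma(u):\nabla u+\min\Big\{2\int F(u),\ \int f(u)\cdot u\Big\}\ge c\|\nabla u\|_2^2-C. \tag{1.2}$$
This is automatic if $\gamma=1$. Write $\vec u=(u,u_t)$ and
$$\mathcal H=H_0^1\times L^2,\quad \mathcal H^1=(H^2\cap H_0^1)\times H_0^1,\quad S(I)=L^5(I;L^{10}),\quad S_1(I)=L^{9/2}(I;L^{54/5}).$$
A *solution* of a nonlinear equation always means one that is continuous in the energy space and lies in $S(I)$ for compact $I$.

### Previous results

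Global attractors for (1.1) with at most cubic growth were obtained by Bocanegra-Rodríguez, Jorge Silva, Ma and Seminario-Huertas [BJMS] for constant coefficients, and by Bocanegra-Rodríguez, Monteiro and Seminario-Huertas [BMS] for variable ones. The paper [BMS] also constructs exponential attractors that are robust as $\lambda+\mu$ degenerates. That construction requires growth strictly below cubic, and the cubic case is left open there.

Strichartz estimates for elastic waves are known in the whole space; see [KKLS] and its references. We know of none for bounded domains, and of no large-data theory for the quintic system even in $\mathbb R^3$. The stabilization result [NYW] for critical elastic waves takes global well-posedness as a hypothesis.

For the scalar quintic wave equation, global well-posedness is due to Grillakis [Gr] and Shatah–Struwe [SS] in $\mathbb R^3$, and to Burq–Lebeau–Planchon [BLP] in bounded domains. For scattering and uniform bounds in $\mathbb R^3$ see Bahouri–Gérard [BG]. The attractor was constructed by Kalantarov–Savostianov–Zelik [KSZ]. This theory rests on multiplier identities adapted to a single light cone. They lose their sign when $c_P\ne c_S$.

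### New results

**Theorem 1 (Strichartz estimates).** If $|I|\le1$, $t_0\in I$, and $u$ is a finite-energy solution of $\rho u_{tt}-\operatorname{div}\sigma(u)=G$ with $u|_{\partial\Omega}=0$, then
$$\|\vec u\|_{L^\infty(I;\mathcal H)}+\|u\|_{S_1(I)}+\|u\|_{S(I)}\lesssim\|\vec u(t_0)\|_{\mathcal H}+\|G\|_{L^1(I;L^2)}.$$

For the exactly quintic case we use the condition
$$\lambda\le\tfrac32\mu,\qquad\text{equivalently}\qquad c_P^2\le\tfrac72c_S^2. \tag{P}$$
It says that the Poisson ratio $\lambda/(2\lambda+2\mu)$ is at most $3/10$. It includes the Poisson solid $\lambda=\mu$ and the whole window $1\le c_P/c_S\le2/\sqrt3$ emphasized in [BMS].

**Theorem 2 (global well-posedness).** Assume that $\gamma=0$, or that (P) holds on $\overline\Omega$ for all media in $\mathcal M$. For every datum in $\mathcal H$, equation (1.1) has a unique solution on $[0,\infty)$. If $\|\vec u(0)\|_{\mathcal H}\le r$, then
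$$\sup_{t\ge0}\big(\|\vec u(t)\|_{\mathcal H}+\|u\|_{S([t,t+1])}\big)\le C_r.$$
The solution map at time $t$ is Lipschitz on this ball, with constant $C_re^{C_rt}$.

**Theorem 3 (scattering).** Let $\rho,\mu>0$ and $-\mu\le\lambda\le\frac32\mu$ be constants. In $\mathbb R^3$, and in a half-space with the Dirichlet condition, the equation
$$\rho u_{tt}-\mu\Delta u-(\lambda+\mu)\nabla\operatorname{div}u+|u|^4u=0$$
is globally well posed in $\dot H_0^1\times L^2$. The norm $\|u\|_{S(\mathbb R)}$ is bounded by a function of the energy, and every solution scatters to linear waves as $t\to\pm\infty$.

**Theorem 4 (robust exponential attractors).** In the setting of Theorem 2, let $\alpha>0$. Let $m_\delta\in\mathcal M$, $0\le\delta\le1$, satisfy $\|m_\delta-m_0\|_\infty\le\delta$, and let $\Theta_\delta(t)$ be the corresponding semigroups. There are compact, positively invariant sets $\mathcal E_\delta\subset\mathcal H$ and numbers $\beta,\theta>0$ such that, uniformly in $\delta$:

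1. $\mathcal E_\delta$ is bounded in $\mathcal H^1$ and has bounded fractal dimension in $\mathcal H$;
2. $\operatorname{dist}_{\mathcal H}(\Theta_\delta(t)B,\mathcal E_\delta)\le C_Be^{-\beta t}$ for every bounded $B\subset\mathcal H$;
3. the symmetric Hausdorff distance between $\mathcal E_\delta$ and $\mathcal E_0$ is at most $C\delta^\theta$.

In particular, each semigroup has a finite-dimensional global attractor that is bounded in $\mathcal H^1$.

We assume smooth coefficients, whereas [BMS] needs only a few derivatives. Condition (P) enters only in Section 5. We do not know whether it can be removed.

Taking $\rho=\mu=1$, $\lambda=-1$ and $u=(u_1,0,0)$, Theorem 2 bounds the Strichartz norm by the energy for the scalar quintic equation in any smooth bounded domain. As [KSZ] points out, the argument of [BLP] gives no such bound. The periodic case is in [SZ].

### Method

We follow the concentration-compactness scheme of Kenig–Merle [KM], which builds on [Bo, BG]. There are four main steps.

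- The divergence and curl solve scalar wave equations with $L^2$ boundary data. This reduces Theorem 1 to the scalar estimates of [BSS].
- Almost commuting vector fields show that a concentrated wave cannot refocus in a short time, despite mode conversion at the boundary. For scalar statements of this type see [GG, IP, LL].
- In the absence of Lorentz invariance we use a virial identity transverse to the momentum, as Pausader [Pa] did for the beam equation. For the Lamé operator this identity has no sign. We correct it by a singular integral, which we control with Burkholder's function [Bu].
- The remaining self-similar scenario is shown to be smooth, in the spirit of [KTV], and is excluded by unique continuation across both light cones.

## 2. Proof of Theorem 1

Up to first-order terms, $-\operatorname{div}\sigma(u)$ equals
$$-\operatorname{div}(\mu\nabla u)-\nabla((\lambda+\mu)\operatorname{div}u).$$
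So we can fix $k_0$ such that $L=-\operatorname{div}\sigma+k_0$ satisfies $Q(u):=\langle Lu,u\rangle\simeq\|\nabla u\|_2^2$ on $H_0^1$. The same expression gives $H^2$ elliptic regularity, the energy estimate and finite propagation speed. By Gronwall's inequality, it suffices to treat
$$\rho u_{tt}+Lu=G,\qquad u|_{\partial\Omega}=0. \tag{2.1}$$
Hölder's inequality gives
$$\|u\|_S\le\|u\|_{S_1}^{9/10}\|u\|_{L^\infty L^6}^{1/10}, \tag{2.2}$$
so only the $S_1$ bound is at issue. Take $I=[0,1]$ and $t_0=0$. By density, take data in $\mathcal H^1$ and $G\in C(I;H_0^1)$. Normalize $\|\vec u(0)\|_{\mathcal H}+\|G\|_{L^1L^2}=1$.

**The boundary trace.** Let $X$ be a smooth extension of the outer normal $\mathbf n$. Multiply (2.1) by $(X\cdot\nabla)u$ and integrate by parts. The boundary integrand is $\frac12\mu|\partial_{\mathbf n}u|^2+\frac12(\lambda+\mu)(\mathbf n\cdot\partial_{\mathbf n}u)^2$. This gives the classical Rellich inequality
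$$\|\partial_{\mathbf n}u\|^2_{L^2(I\times\partial\Omega)}\lesssim\|\vec u\|_{L^\infty\mathcal H}^2+\Big|\iint G\cdot(X\cdot\nabla)u\Big|. \tag{2.3}$$

**Scalar equations.** Up to first-order terms, $\rho^{-1}L=-c_P^2\nabla\operatorname{div}+c_S^2\operatorname{curl}\operatorname{curl}$. Let $q$ be $\operatorname{div}u$ or a component of $\operatorname{curl}u$, and let $c$ be $c_P$ or $c_S$ accordingly. For the metric $\mathsf g=c^{-2}dx^2$, taking the divergence or curl of the equation gives
$$q_{tt}-\Delta_{\mathsf g}q=R,\qquad q|_{\partial\Omega}=\psi,$$
where, by the energy estimate and (2.3),
$$\|q(0)\|_2+\|q_t(0)\|_{H^{-1}}+\|R\|_{L^1H^{-1}}+\|\psi\|_{L^2(I\times\partial\Omega)}\lesssim1.$$
Indeed, the coupling terms in $R$ contain at most two derivatives of $u$.

Let $A=-\Delta_{\mathsf g}$ with the Dirichlet condition. We use three known results.

- [BSS, Theorem 1.1], with the admissible triple $(9/2,6,7/9)$, gives
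$$\|A^{-7/18}e^{\pm it\sqrt A}\varphi\|_{L^{9/2}(I;L^6)}\lesssim\|\varphi\|_2. \tag{2.4}$$
- For $1<r<\infty$ and $0\le s<1/r$, the domain of $A^{s/2}$ in $L^r$ is $H^{s,r}(\Omega)$, with no boundary condition [Se].
- If a continuous operator-valued kernel $K(t,s)$ defines a bounded map from $L^2_s$ to $L^{9/2}_t$, then so does $1_{s<t}K(t,s)$, with comparable bound [CK].

The constants in the first two are controlled by ellipticity and finitely many derivatives of the metric, so they are uniform on $\mathcal M$.

Define $B$ by $\langle B\psi,\varphi\rangle=-\int_{\partial\Omega}\psi\,\partial_{\mathbf n}\varphi$ for $\varphi\in D(A)$, using the normal and measures of $\mathsf g$. Testing against eigenfunctions of $A$ gives
$$q(t)=\cos(t\sqrt A)q(0)+\frac{\sin t\sqrt A}{\sqrt A}q_t(0)+\int_0^t\frac{\sin(t-s)\sqrt A}{\sqrt A}\big(R(s)+B\psi(s)\big)\,ds.$$
Estimate (2.4) handles every term except the one containing $\psi$. The dual of the scalar version of (2.3) is
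$$\Big\|\int_Ie^{\mp is\sqrt A}A^{-1/2}B\psi(s)\,ds\Big\|_2\lesssim\|\psi\|_{L^2(I\times\partial\Omega)}.$$
Combine this with (2.4) and apply [CK]. To make the kernel continuous, insert a spectral cutoff and remove it afterwards. We obtain
$$\|A^{-7/18}q\|_{L^{9/2}L^6}\lesssim1.$$

**Recovering $u$.** Since $7/9<5/6$, the result of [Se] with $r=6/5$ and duality show that the extension of $q$ by zero is bounded in $L^{9/2}H^{-7/9,6}(\mathbb R^3)$. Because $u\in H_0^1$, extension by zero commutes with its divergence and curl. The identity
$$(1-\Delta)u=u-\nabla\operatorname{div}u+\operatorname{curl}\operatorname{curl}u\quad\text{on }\mathbb R^3$$
now bounds $u$ in $L^{9/2}H^{2/9,6}\subset S_1$. ∎

## 3. Concentrating waves

Put $N(u)=|u|^4u$. Until Section 7 we consider
$$\rho u_{tt}+Lu+N(u)=0,\qquad E(u)=\tfrac12\int\rho|u_t|^2+\tfrac12Q(u)+\tfrac16\|u\|_6^6. \tag{3.1}$$
Functions are extended by zero, and $\dot{\mathcal H}=\dot H^1(\mathbb R^3)\times L^2(\mathbb R^3)$.

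A *frame* is a sequence $(m_n,x_n,h_n)$ such that $m_n\to m$ in $\mathcal M$, $x_n\to x_\infty$ in $\overline\Omega$, $0<h_n\to0$, and $\operatorname{dist}(x_n,\partial\Omega)/h_n$ converges in $[0,\infty]$. The rescaling
$$u^\sharp(s,y)=h_n^{1/2}u(h_ns,x_n+h_ny)$$
preserves the norms in Theorem 1 and the left side of (2.3). Convergence *in the frame* means convergence of rescaled data in $\dot{\mathcal H}$.

The domains $\Omega_n=(\Omega-x_n)/h_n$ converge to a domain $D$, which is $\mathbb R^3$ or a half-space. Let $\mathcal H(D)$ be the closure in $\dot{\mathcal H}$ of the data in $C_c^\infty(D)$. Weak limits in the frame lie in $\mathcal H(D)$, and every element of $\mathcal H(D)$ is a strong limit. The *model equations* are (2.1) and (3.1) on $D$, with constant coefficients $m(x_\infty)$ and $k_0=0$.

**Lemma 5.** Let $v_n$ solve (2.1) in the media $m_n$. Suppose that the data converge in the frame to $\Phi$, and that the rescaled forcing is $G1_{\Omega_n}$ with $G\in L^1(\mathbb R;L^2(D))$. Let $V$ be the corresponding model solution.

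(a) On compact time intervals, $v_n^\sharp\to V$ uniformly in energy norm and in $S$. The model equation satisfies Theorem 1 with $I=\mathbb R$.

(b) If $\tau_n\to0$, then $\|v_n^\sharp-V\|_{S(\{|s|\le\tau_n/h_n\})}\to0$.

*Proof.* (a) Passing to the limit in the equation and using uniqueness gives $\vec v_n^{\,\sharp}(s_n)\rightharpoonup\vec V(s)$ whenever $s_n\to s$. This step needs only weak convergence of the data. The energy identity shows that the energies converge, so the convergence is strong. The model Strichartz estimates follow from Theorem 1 by Fatou's lemma. Convergence in $S$ follows from (2.2).

(b) Truncate $G$ in time, use (a) to restart after its support, and approximate the new data. By Theorem 1, this reduces us to $G=0$ and rescaled data equal to a fixed $\Phi\in C_c^\infty(D)$. By (a), (2.2) and time reversal, it suffices to prove
$$\|v_n(t_n)\|_6\to0\quad\text{whenever }t_n\to0\text{ and }t_n/h_n\to\infty. \tag{3.2}$$

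Energy conservation at three regularity levels gives $\|v_n(t)\|_{H^k}\lesssim h_n^{1-k}$ for $k=0,1,2$. If (3.2) fails, the inequality $\|v\|_6^6\le\|v\|_2^2\|v\|_\infty^4$ gives points $y_n$ with $h_n^{1/2}|v_n(t_n,y_n)|\gtrsim1$. Finite speed gives $|y_n-x_n|\lesssim t_n$. The $H^2$ bound makes the rescaled functions equicontinuous. Hence, along a subsequence, $\vec v_n(t_n)$ has a nonzero weak limit in the frame $(m_n,y_n,h_n)$. Call its limit domain $D'$.

After a diagonal extraction we obtain a bounded linear operator $K:\mathcal H(D)\to\mathcal H(D')$ as follows. Approximate the datum in the first frame, evolve freely for time $t_n$, and take the weak limit in the second frame. We have just seen that $K\ne0$. We show that every operator obtained in this way is zero. Identify data with free model waves, and let $V$ have data in $C_c^\infty(D)$.

Pass to a subsequence on which $\operatorname{dist}(x_n,\partial\Omega)/t_n$ converges in $[0,\infty]$.

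- If the limit is infinite, $v_n$ does not reach the boundary for $|t|\le2t_n$. Put $p_n=x_n$.
- Otherwise, rotate so that the inner normal at $x_\infty$ is $e_3$, and flatten the boundary by a chart whose differential at $x_\infty$ is the identity. In this chart, let $p_n$ be the projection of $x_n$ to the boundary.

In both cases we may assume $(x_n-p_n)/t_n\to de_3$ with $0\le d<\infty$, and $(y_n-p_n)/t_n\to e\in\mathbb R^3$.

Let $\mathcal P=\partial_t^2+\rho^{-1}L$ and $Z=t\partial_t+(x-p_n)\cdot\nabla$. For $|t|\le2t_n$ we have $|x-p_n|\lesssim t_n$ on the support of $v_n$. Therefore
$$[\mathcal P,Z]v_n=2\mathcal Pv_n+O\big(t_n|\nabla^2v_n|+|\nabla v_n|+|v_n|\big).$$
It follows that each of
$$h_n\partial_tv_n,\qquad h_n\partial_1v_n,\qquad h_n\partial_2v_n,\qquad (h_n/t_n)Zv_n$$
satisfies the Dirichlet condition and solves the free equation with an error $O(t_n)$ in $L^1([-2t_n,2t_n];L^2)$. Taking limits in the two frames gives
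$$K\partial_sV=\partial_sKV,\qquad K\partial_jV=\partial_jKV\ \ (j=1,2),\qquad K(d\,\partial_3V)=(\partial_s+e\cdot\nabla)KV. \tag{3.3}$$

If $d=0$, then $KV$ is constant along the direction $(1,e)$. Since $KV\in S(\mathbb R)$, it vanishes. This covers every case in which $D$ is a half-space. By conservation of the energy inner product, $K^*$ is the operator obtained by exchanging the frames and reversing time. So $K=0$ also when $D'$ is a half-space.

There remains the case $d>0$, $D=D'=\mathbb R^3$. Free waves are annihilated by $(\partial_s^2-c_P^2\Delta)(\partial_s^2-c_S^2\Delta)$. Iterating (3.3), we see that the spacetime Fourier transform of $KV$ is annihilated by
$$\prod_{c\in\{c_P,c_S\}}\big[\tau^2-c^2(\xi_1^2+\xi_2^2)-c^2d^{-2}(\tau+e\cdot\xi)^2\big].$$
That transform is given by densities on the cones $\tau^2=c'^2|\xi|^2$, $c'\in\{c_P,c_S\}$. A quadratic form that vanishes on a set of positive measure in such a cone is a multiple of $\tau^2-c'^2|\xi|^2$. Neither factor is such a multiple: the terms $\tau\xi_j$ would force $e=0$, and then the factor contains $\xi_1^2$ but not $\xi_3^2$. Hence $KV=0$. ∎

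**Local theory.** We have
$$\|N(u)-N(v)\|_{L^1L^2}\lesssim(\|u\|_S+\|v\|_S)^4\|u-v\|_S.$$
With Theorem 1, contraction on subintervals of small $S$ norm gives the standard local theory. It holds on $\Omega$ for $|I|\le1$, and on model domains for all $I$. Solutions exist locally, are unique and conserve energy. They continue as long as the $S$ norm is finite, and small energy implies small $S$ norm.

The same argument gives **stability**. Suppose $\|\tilde u\|_{S(I)}\le M$, and $\tilde u$ solves the Cauchy problem up to errors of size $\epsilon\le\epsilon(M)$ in the data and in $L^1L^2$. Then the exact solution exists on $I$ and is within $C(M)\epsilon$ of $\tilde u$, in energy norm and in $S(I)$.

**Lemma 6.** Let $u_n$ solve (3.1) with data converging in a frame to $\Phi$. Let $U$ be the maximal model solution with data $\Phi$, defined on $J$.

(a) On compact subintervals of $J$, $u_n^\sharp\to U$ uniformly in energy norm and in $S$.

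(b) If $U\in S(J\cap[0,\infty))$ and $\tau_n\to0$, then $\|u_n^\sharp-U\|_{S([0,\tau_n/h_n])}\to0$. The same holds backward in time.

*Proof.* Apply Lemma 5 with $G=-N(U)$ on the interval in question. The resulting $v_n$ solve (3.1) with errors $o(1)$ in $L^1L^2$. Now use stability. ∎

## 4. A minimal solution

Let $\Lambda(E)$ be the supremum of $\|u\|_{S(I)}$ over all media in $\mathcal M$ and all solutions of (3.1) with energy at most $E$ on compact intervals with $|I|\le1$.

**Proposition 7.** Suppose $\Lambda(E)=\infty$ for some $E$. Then one of the model equations on $\mathbb R^3$ has a nonzero maximal solution whose orbit is precompact in $\dot{\mathcal H}$ modulo translations and dilations.

*Proof.* Let $E_c=\sup\{E:\Lambda(E)<\infty\}\in(0,\infty)$. Choose solutions $u_n$ with $E(u_n)\to E_c$ and $\|u_n\|_{S(I_n)}\to\infty$.

For $G=-N(u)$, the last integral in (2.3) equals $\frac16\iint(\operatorname{div}X)|u|^6$. So the boundary traces are bounded in terms of the energy. Divide $I_n$ into many pieces of equal, still divergent, $S$ norm. By the pigeonhole principle we can arrange
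$$|I_n|\to0,\qquad\|\partial_{\mathbf n}u_n\|_{L^2(I_n\times\partial\Omega)}\to0. \tag{4.1}$$
Call a sequence $t_n\in I_n$ *central* if the $S$ norm of $u_n$ diverges on both components of $I_n\setminus\{t_n\}$. We pass to subsequences freely.

*Step 1. If $t_n\in I_n$ and $\vec u_n(t_n)\rightharpoonup\Phi\ne0$ in a frame, then the convergence is strong.*

Translate time so that $t_n=0$. Write $\vec u_n(0)=\phi_n+r_n$, where $\phi_n\to\Phi$ and $r_n\rightharpoonup0$ in the frame. The Brezis–Lieb lemma gives
$$E(u_n)=E(\phi_n)+E(r_n)+o(1).$$
If $\|r_n\|_{\mathcal H}$ stays away from zero, both energies on the right stay below some $E'<E_c$. The solutions $v_n,w_n$ with data $\phi_n,r_n$ are then bounded in $S([-\frac12,\frac12])$. By Lemma 6, the model solution $U$ with data $\Phi$ lies in $S(\mathbb R)$, and $v_n^\sharp-U\to0$ in $S(I_n/h_n)$.

By Rellich's compactness theorem, $w_n^\sharp$ converges in $L^5_{\rm loc}(\mathbb R^4)$. Its limit lies in $S(\mathbb R)$ and solves the model equation with zero data, so it vanishes. Approximating $U$ in $S(\mathbb R)$ by bounded, compactly supported functions, we get
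$$\big\||v_n||w_n|\big\|_{L^{5/2}(I_n;L^5)}\to0.$$
Hence $N(v_n+w_n)-N(v_n)-N(w_n)\to0$ in $L^1(I_n;L^2)$. Stability now bounds $\|u_n\|_{S(I_n)}$, a contradiction.

*Step 2. At any central sequence, $\vec u_n(t_n)$ converges strongly in some frame to a nonzero limit.*

Choose $t_n''>t_n$ with $\|u_n\|_{S([t_n,t_n''])}=1$. On this interval the $S_1$ norm is bounded. Let $P_M$ denote Littlewood–Paley projections on $\mathbb R^3$, and take $M_n\simeq|I_n|^{-1/2}$. Bernstein's inequality gives
$$\|P_{\le M_n}u_n\|_{S(I_n)}\lesssim(M_n|I_n|)^{1/5}\to0.$$
By (2.2), $\|P_{>M_n}u_n(t_n')\|_6\gtrsim1$ for some $t_n'\in[t_n,t_n'']$. The refined Sobolev inequality [GMO],
$$\|v\|_6\lesssim\|\nabla v\|_2^{1/3}\Big(\sup_MM^{-1/2}\|P_Mv\|_\infty\Big)^{2/3}, \tag{4.2}$$
gives a frame with $h_n\lesssim1/M_n$ in which $\vec u_n(t_n')$ has a nonzero weak limit. By Step 1 the limit is strong.

The sequence $t_n'$ is central. By Lemma 6(b), the corresponding model solution has infinite $S$ norm in both time directions. Since $\|u_n\|_{S([t_n,t_n'])}\le1$, Lemma 6(a) shows that $(t_n-t_n')/h_n$ stays in a compact part of its lifespan. The same lemma then gives the claim.

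*Step 3.* Fix a central sequence $t_n$, and let $U$, defined on $J$, be the model solution given by Step 2. It has infinite $S$ norm in both directions. For each $s\in J$, the sequence $t_n+h_ns$ is central.

Given $s_k\in J$, choose $n_k$ increasing so fast that $t_{n_k}+h_{n_k}s_k$ is central and the rescaled data at this time are within $1/k$ of $\vec U(s_k)$. By Step 2, a subsequence of $\vec U(s_k)$ converges modulo translations and dilations.

Finally, the extension of $u_n$ by zero solves the equation on $\mathbb R^3$ with a source carried by $\partial\Omega$, of density $O(|\partial_{\mathbf n}u_n|)$. By (4.1) and scale invariance, the rescaled source tends to zero in distributions. So $U$ solves the model equation on all of $\mathbb R^3$, even if $D$ is a half-space. It is maximal there because its $S$ norm diverges at both ends of $J$. ∎

After rescaling $t$ and $x$, the model equation on $\mathbb R^3$ becomes
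$$U_{tt}+L_\kappa U+N(U)=0,\qquad L_\kappa=-\Delta-\kappa\nabla\operatorname{div}, \tag{4.3}$$
with $\kappa=(\lambda+\mu)/\mu$. Its speeds are $1$ and $c=\sqrt{1+\kappa}$, and (P) reads $c^2\le7/2$. It is invariant under $U\mapsto U^\ell=\ell^{1/2}U(\ell t,\ell x)$.

Call a solution on $(0,\infty)$ *almost self-similar* if $\{\vec U^\ell(1):\ell>0\}$ is precompact in $\dot{\mathcal H}$.

## 5. A virial inequality with a nonlocal correction

**Proposition 8.** Let $1\le c^2\le7/2$. If (4.3) has a solution as in Proposition 7, then it has a nonzero almost self-similar solution.

Write $\xi_\perp=(0,\xi_2,\xi_3)$, and similarly for other vectors. Put $\vartheta=(c-1)/(c+1)$. Let $T$ be the Fourier multiplier with symbol
$$T(\xi)a=\frac{\xi_1}{\xi_1^2+\vartheta^{-2}|\xi_\perp|^2}\big(a_1\xi_\perp-(\xi_\perp\cdot a)e_1\big),$$
and let $T=0$ if $c=1$. The symbol is real, even and antisymmetric. Thus $T$ is skew-adjoint on $L^2$, and it is bounded on $L^6$ by Mikhlin's theorem. Our multiplier is the skew-symmetric operator
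$$\mathcal X=x_\perp\cdot\nabla+1+T.$$

**Lemma 9.** $\langle L_\kappa w,\mathcal Xw\rangle\ge0$ for $w\in C_c^\infty$.

*Proof.* Integration by parts gives
$$\langle L_\kappa w,(x_\perp\cdot\nabla+1)w\rangle=\|\nabla_\perp w\|_2^2+\kappa\langle\operatorname{div}w,\partial_2w_2+\partial_3w_3\rangle.$$
Also $\langle\Delta w,Tw\rangle=0$. By Plancherel, we must show that for real vectors $a$,
$$q=|\xi_\perp|^2|a|^2+\kappa(\xi\cdot a)\big(\xi_\perp\cdot a+\xi\cdot T(\xi)a\big)\ge0.$$
By homogeneity and rotation about $e_1$, take $\xi=(\cos\phi,\sin\phi,0)$. Write $a=z_1\xi+z_2(-\sin\phi,\cos\phi,0)+z_3e_3$. Then
$$q=\sin^2\phi\,\Big[c^2z_1^2+z_2^2+z_3^2+\kappa\frac{(\vartheta^{-2}-1)\sin\phi\cos\phi}{\cos^2\phi+\vartheta^{-2}\sin^2\phi}\,z_1z_2\Big].$$
The coefficient of $z_1z_2$ has modulus at most $\kappa(1-\vartheta^2)/(2\vartheta)=2c$. Hence $q\ge0$. ∎

**Lemma 10.** $|\langle N(w),Tw\rangle|\le\frac{15}4(2-\sqrt2)\,\vartheta\,\|w\|_6^6$ for $w\in L^6$.

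*Proof.* Let $T_1$ be the multiplier with $\vartheta$ replaced by $1$. Then $T(\xi)=\vartheta T_1(\xi_1,\xi_2/\vartheta,\xi_3/\vartheta)$. After a dilation of $(x_2,x_3)$, it suffices to treat $T_1$, and we may take $w\in C_c^\infty$.

*A pointwise inequality.* Let $\mathsf B(x,y)=(|y|-5|x|)(|x|+|y|)^5$ be Burkholder's function. We claim that
$$4000\,|x|^4\big(x\cdot y-\tfrac{15}4|x|^2\big)\le\mathsf B\big(x-\tfrac2{25}y,\,y\big). \tag{5.1}$$
The derivative of $\mathsf B(x,y)$ with respect to $|x|^2$ is $-15(|x|+|y|)^4$, which is decreasing. So for fixed $|x|$ and $|y|$, the right side of (5.1) is concave in $x\cdot y$, while the left side is affine. By homogeneity and continuity, it suffices to take $|x|=1$ and $y=zx$. We must then show
$$\Psi(z):=\big(|z|-5|1-0.08z|\big)\big(|z|+|1-0.08z|\big)^5\ge4000\big(z-\tfrac{15}4\big).$$

- If $z\le-\frac{25}3$ or $\frac{25}7\le z\le\frac{15}4$, then $\Psi\ge0$, which suffices.
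- If $-\frac{25}3\le z\le0$, put $r=1+1.08|z|\in[1,10]$. Then $-\Psi=\frac59(10-r)r^5$. Since $(10-r)r^4\le8192$ and $r\le\frac56(\frac{15}4-z)$, we get $-\Psi\le3793(\frac{15}4-z)$.
- If $0\le z\le\frac{25}7$, then $-\Psi=(5-1.4z)(1+0.92z)^5\le1.4(\frac{30}7)^5(\frac{25}7-z)\le2025(\frac{15}4-z)$.
- If $z=\frac{15}4+r\le\frac{25}2$ with $r\ge0$, then $\Psi=(0.25+1.4r)(4.45+0.92r)^5\ge1700(0.25+1.4r)(1+r)\ge4500r$.
- If $z\ge\frac{25}2$, then $\Psi\ge0.6z^6\ge4000z$.

This proves (5.1).

*A martingale inequality.* Let $\mathsf W$ be Brownian motion in $\mathbb R^3$. Let $dX=G\,d\mathsf W$ and $dY=H\,d\mathsf W$, with $X_0$ deterministic and $Y_0=0$. Suppose the matrices $G,H$ are bounded and satisfy $|H|\le|G|$ and $G:H=0$. Then $|H|\le|G-\frac2{25}H|$.

For $x,y\ne0$, put $s=|x|+|y|$. Let $h_r,k_r$ be the components of vectors $h,k$ along $x,y$ respectively. The Hessian of $\mathsf B$ in the direction $(h,k)$ is
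$$30s^4(k_r^2-|h|^2)-120|x|s^3(h_r+k_r)^2+6s^4\Big(1-\frac{4|x|}{|y|}\Big)(|k|^2-k_r^2).$$
This is at most $30s^4(|k|^2-|h|^2)$. Itô's formula therefore gives $\mathbb E\,\mathsf B(X_t-\frac2{25}Y_t,Y_t)\le0$. To avoid the singular set, append a constant coordinate $\epsilon$ to both arguments and let $\epsilon\to0$. By (5.1),
$$\mathbb E\,N(X_t)\cdot Y_t\le\tfrac{15}4\,\mathbb E|X_t|^6. \tag{5.2}$$

*Representation of $T_1$.* We use heat martingales as in [BM]. Put $k=2-\sqrt2$. Define a linear map $\mathcal A$ on $3\times3$ matrices by setting, for $j=2,3$,
$$(\mathcal AG)_{11}=-(1-k)(G_{22}+G_{33}),\quad(\mathcal AG)_{jj}=(1-k)G_{11},\quad(\mathcal AG)_{j1}=kG_{1j},\quad(\mathcal AG)_{1j}=-kG_{j1},$$
with the other entries zero. Since $\sqrt2(1-k)=k$, we have
$$|\mathcal AG|\le k|G|,\qquad G:\mathcal AG=0,\qquad\mathcal A(a\otimes\xi)\xi=|\xi|^2T_1(\xi)a.$$
For $0\le s\le t$ let $X_s=(e^{(t-s)\Delta/2}w)(\mathsf W_s)$. Then $G_s=(\nabla e^{(t-s)\Delta/2}w)(\mathsf W_s)$. Take $H=\pm k^{-1}\mathcal AG$ and integrate (5.2) over the starting point of $\mathsf W$. The right side becomes $\frac{15}4\|w\|_6^6$. By Itô's isometry, the left side becomes
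$$\pm k^{-1}\int_0^t\big\langle\nabla e^{s\Delta/2}N(w),\,\mathcal A\nabla e^{s\Delta/2}w\big\rangle\,ds.$$
By Plancherel, this tends to $\pm k^{-1}\langle N(w),T_1w\rangle$ as $t\to\infty$. ∎

If $c^2\le7/2$, then $c<1.871$ and $\vartheta<0.3034$. Also $\frac{15}4(2-\sqrt2)<2.1967$. The product of these two bounds is less than $0.6665$, so
$$c_0:=\tfrac23-\tfrac{15}4(2-\sqrt2)\vartheta>0. \tag{5.3}$$

*Proof of Proposition 8.* Let $U$ be the given solution, defined on $J$. Choose centres $x(t)$ and scales $h(t)$ that make the rescaled orbit precompact. Its closure does not contain zero, by energy conservation.

Apply the local theory on this compact set. There is $\epsilon_1>0$ such that $|t'-t|\le\epsilon_1h(t)$ implies
$$t'\in J,\qquad h(t')\simeq h(t),\qquad|x(t')-x(t)|\lesssim h(t).$$
By piecewise linear interpolation, we may therefore assume that $x$ and $h$ are Lipschitz on $J$. Compactness also gives $\int_t^{t+\epsilon_1h(t)}\|U\|_6^6\gtrsim h(t)$. Hence, for $I=[t_1,t_2]\subset J$,
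$$|I|\lesssim\int_I\|U\|_6^6\,dt+h(t_2). \tag{5.4}$$
The momentum $(\int U_t\cdot\partial_jU)_{j}$ is conserved. After a rotation it is parallel to $e_1$.

Put $y=x-x(t)$. By compactness and Hardy's inequality,
$$\eta(R)=\sup_t\Big(\big\||\nabla_{t,x}U|+|U|/|y|\big\|_{L^2(|y|>Rh(t))}+\|U\|_{L^6(|y|>Rh(t))}\Big)\to0\quad\text{as }R\to\infty.$$
Let $\bar h=\max_Ih$. Let $\chi$ be a standard cutoff, equal to $1$ for $|y|\le R\bar h$ and supported in $|y|\le2R\bar h$. The functions $w=\chi U$ and $\pi=\chi U_t$ satisfy
$$w_t=\pi+r_1,\qquad\pi_t=-L_\kappa w-\chi N(U)+r_2,$$
$$\|r_1\|_2+R\bar h\big(\|\nabla r_1\|_2+\|r_2\|_2\big)\lesssim\eta(R).$$
Centre $\mathcal X$ at $x(t)$ and put $\mathcal V=\langle\pi,\mathcal Xw\rangle$. Since $\mathcal X$ is skew-symmetric and $\|\mathcal Xw\|_2\lesssim R\bar h$,
$$\mathcal V'=-\langle L_\kappa w,\mathcal Xw\rangle-\langle\chi N(U),\mathcal Xw\rangle-\langle\pi,\dot x_\perp\cdot\nabla w\rangle+O(\eta(R)).$$
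The first pairing is understood as the quadratic form in Lemma 9, which is continuous on $\dot H^1$. The identity is justified by mollifying $U$ in space, because $N(U)\in L^1(I;L^2)$.

The first term is nonpositive. The third is $O(\eta(R))$, since the transverse momentum vanishes. Integration by parts gives
$$\langle\chi N(U),\mathcal Xw\rangle=\tfrac23\|w\|_6^6+\langle N(w),Tw\rangle+O(\eta(R)).$$
By Lemma 10 and (5.3),
$$\mathcal V'\le-c_0\|U\|_6^6+C\eta(R).$$
Splitting space at $|y|=R'h(t)$, we also have $|\mathcal V(t)|\lesssim R'h(t)+R\bar h\,\eta(R')$ for every $R'\ge1$.

Integrate over $I$ and use (5.4). First fix $R$ large to absorb $\eta(R)|I|$. Then fix $R'$ large, using $\bar h\le h(t_1)+C|I|$. We obtain
$$t_2-t_1\lesssim h(t_1)+h(t_2)\qquad\text{for all }t_1<t_2\text{ in }J. \tag{5.5}$$

At a finite endpoint of $J$ we have $h\to0$. So (5.5) shows that $J$ is unbounded, and after time reversal $\sup J=\infty$. By (5.5) and the Lipschitz bounds, $h(t)\simeq t$ and $|x(t)|\lesssim t$ for large $t$. Thus $\{\vec U^\ell(1):\ell\ge\ell_0\}$ is precompact. By stability, a sequence $U^{\ell_n}$ with $\ell_n\to\infty$ converges on compact subintervals of $(0,\infty)$. The limit is almost self-similar and has the same energy as $U$. ∎

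## 6. Almost self-similar solutions vanish

**Proposition 11.** For every $\kappa\ge0$, every almost self-similar solution $U$ of (4.3) is zero.

Take the energy density $\frac12(|U_t|^2+|\nabla U|^2+\kappa(\operatorname{div}U)^2)+\frac16|U|^6$. By Cauchy–Schwarz, its flux is at most $c$ times the density. By compactness, the energy outside any fixed ball about the origin tends to zero as $t\to0$. Therefore
$$\operatorname{supp}U\subset\{|x|\le ct\}. \tag{6.1}$$

### 6.1 Smoothness

**Lemma 12.** $|\partial_{t,x}^\nu U|\le C_\nu t^{-1/2-|\nu|}$ for every multi-index $\nu$.

*Proof.* First let $v$ be a free wave of unit energy with data supported in a ball of radius $R$. It is a finite sum of terms $e^{\pm ic't|D|}|D|^{-1}a(D)\nabla_{t,x}v(0)$, where $c'\in\{1,c\}$ and $a$ is homogeneous of degree zero and smooth off the origin. At frequency $M$, stationary phase bounds the kernel by
$$CMt^{-1}\big(1+M\big||x|-c't\big|\big)^{-2}.$$
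Its $L^2$ norm on any ball of radius $R$ is $O(M^{1/2}R/t)$. By (4.2) and (2.2),
$$\|v\|_{S([t,\infty))}\lesssim(R/t)^{1/15}. \tag{6.2}$$

Fix a unit vector $e$ and let $w=U(t,x+e)-U(t,x)$. Then $\|w(t)\|_2\lesssim1$. For $j\ge0$ put
$$I_j=[2^j,2^{j+1}],\qquad s_j=\|w\|_{S(I_j)},\qquad n_j=\|(\partial_t^2+L_\kappa)w\|_{L^1(I_j;L^2)}.$$
By stability, $\{U^\ell\}$ is precompact in $S([1,2])$. So the part of $U$ on $I_j$ where $|U|>M2^{-j/2}$ has uniformly small $S$ norm when $M$ is large. Consequently, for each $\epsilon>0$,
$$n_j\le\epsilon s_j+C_\epsilon2^{-j}. \tag{6.3}$$
Duhamel's formula from time $1$, with (6.1) and (6.2), gives
$$s_j\lesssim2^{-j/15}+\sum_{i\le j}2^{-(j-i)/15}n_i.$$
Taking $\epsilon$ small yields $s_j+n_j\lesssim2^{-j/30}$. Hence $\Sigma_j:=\sum_{i\ge j}n_i\lesssim2^{-j/30}$.

By compactness, $\|\vec w(t)\|_{\dot{\mathcal H}}\to0$ as $t\to\infty$. The Strichartz estimate from $t=\infty$ therefore gives
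$$s_j+\sup_{t\ge2^j}\|\vec w(t)\|_{\dot{\mathcal H}}\lesssim\Sigma_j.$$
With (6.3), this implies $(1-C\epsilon)\Sigma_j\le\Sigma_{j+1}+C_\epsilon2^{-j}$. Choose $\epsilon$ with $1<(1-C\epsilon)^{-1}<2^{1/30}$ and iterate. We get $\Sigma_j\lesssim2^{-j}$.

These bounds hold uniformly for all $U^\ell$, and so they control arbitrarily small difference quotients of $U$. This proves the case $k=1$ of
$$\|\nabla^k\vec U(t)\|_{\dot{\mathcal H}}\lesssim_k t^{-k}. \tag{6.4}$$
Agmon's inequality then gives $\|U(t)\|_\infty\lesssim t^{-1/2}$. If (6.4) holds for some $k\ge1$, the Moser product estimate gives
$$\|\nabla^{k+1}N(U)\|_2\lesssim\|U\|_\infty^4\|\nabla^{k+1}U\|_2\lesssim t^{-k-2}.$$
The energy inequality from $t=\infty$, applied to difference quotients of $\nabla^kU$, gives (6.4) for $k+1$. Sobolev embedding and the equation finish the proof. ∎

### 6.2 A Carleman estimate

Fix $v>0$. Put $d=v-|x|/t$, $\Box_a=\partial_t^2-a^2\Delta$, and $\|w\|_{(m)}=\|t^{m-2}w\|_{L^2(dt\,dx)}$.

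**Lemma 13.** Fix $a>0$ and $m\in\mathbb R$. Let $w$ be smooth, supported in $\{d\ge0\}$, and compactly supported in $t\in(0,\infty)$. There are $C$ and $k\in\mathbb N$, independent of $w$ and of $n\in\mathbb N$, such that:

(a) if $v\le a$, then $\|d^{-n}w\|_{(m)}\le C\|d^{-n-k}\Box_aw\|_{(m+2)}$;

(b) if $v>a$, then $\|1_{\{d<(v-a)/2\}}d^{-n}w\|_{(m)}\le C\|d^{-n}\Box_aw\|_{(m+2)}$.

*Proof.* (a) Use coordinates $at=e^s\cosh r$ and $x=e^s\sinh r\,\omega$, with $\omega\in S^2$. Then
$$|x|\Box_aw=a^2e^{-2s}\mathsf P(|x|w),\qquad\mathsf P=\partial_s^2-\partial_r^2-\frac{\Delta_\omega}{\sinh^2r}.$$
For $j\ge1$ let $z=e^{(m-1)s+jr}|x|w$. Conjugating $\mathsf P$ by the exponential weight gives $\mathsf S+\mathsf A$, where
$$\mathsf S=\mathsf P+(m-1)^2-j^2,\qquad\mathsf A=2j\partial_r-2(m-1)\partial_s.$$
Near $r=0$ we have $z=O(r)$ and $\nabla_\omega z=O(r^2)$. At infinity $z$ decays faster than any exponential, because $w$ vanishes to infinite order at $d=0$. Integration by parts in $L^2(ds\,dr\,d\omega)$ gives
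$$\langle\mathsf Sz,\mathsf Az\rangle=j\int_{r=0}|z_r|^2+2j\int\frac{\cosh r}{\sinh^3r}|\nabla_\omega z|^2\ge0,\qquad\langle\mathsf Az,z/r\rangle=j\|z/r\|^2.$$
Thus $\|z/r\|\le\|\mathsf Az\|\le\|(\mathsf S+\mathsf A)z\|$.

On $\{d>0\}$, the function
$$\frac1d=\frac{1+e^{2r}}{(a+v)-(a-v)e^{2r}}$$
is a convergent power series in $e^{2r}$ with nonnegative coefficients. Summing the squared inequalities over $j$, we may therefore replace the weight $e^{jr}$ by $e^rd^{-n}$, with the same constant.

Now return to $(t,x)$. We have $dt\,dx=a^{-1}e^{4s}\sinh^2r\,ds\,dr\,d\omega$, $e^s=at/\cosh r$, and $r\le e^r\le(2a/d)^{1/2}$. So the change of variables costs only a fixed power of $d$. Shifting $n$ proves (a).

(b) Let $0<\epsilon\le(v-a)/2$ and $d(t,x)<\epsilon$. Any point $(t',x')$ of $\{d\ge0\}$ in the backward cone of speed $a$ from $(t,x)$ satisfies $d(t',x')<\epsilon$ and $t'\ge t/2$. Kirchhoff's formula gives
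$$\|1_{\{d<\epsilon\}}w(t)\|_2\le\int_{t/2}^t(t-t')\|1_{\{d<\epsilon\}}\Box_aw(t')\|_2\,dt'.$$
Hence $\|1_{\{d<\epsilon\}}w\|_{(m)}\le C\|1_{\{d<\epsilon\}}\Box_aw\|_{(m+2)}$. The weight $d^{-2n}1_{\{d<(v-a)/2\}}$ is a positive superposition of these indicator functions, which proves (b). ∎

### 6.3 Proof of Proposition 11

Suppose $U\ne0$. Let $\mathcal K$ be the closure of $\{U^\ell\}$ in $C^\infty_{\rm loc}(\{t>0\})$. It is compact and invariant under scaling. Its elements are solutions with the same positive energy, and they satisfy (6.1) and Lemma 12.

By compactness, there is a least $v$ such that some element of $\mathcal K$ is supported in $\{|x|\le vt\}$. We have $0<v\le c$. Rename that element $U$. By Taylor's formula, $|U|\le C_jd^jt^{-1/2}$ on its support, for every $j$.

The equation gives $\Box_1U=\kappa\nabla\operatorname{div}U-N(U)$ and $\Box_c\operatorname{div}U=-\operatorname{div}N(U)$. Hence
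$$\Box_c\Box_1U=-\kappa\nabla\operatorname{div}N(U)-\Box_cN(U).$$
For every $j$, it follows that
$$|\Box_c\Box_1U|\lesssim|U|^4|\partial^2U|+|U|^3|\partial U|^2\le C_jd^jt^{-4}|U|. \tag{6.5}$$

For large $\tau$, let $\zeta$ be a cutoff in $\log t$ with uniformly bounded derivatives, equal to $1$ on $[1,\tau]$ and supported in $[\frac12,2\tau]$. Apply Lemma 13 to $\zeta U$ with $a=1$. Then apply part (a) to $\Box_1(\zeta U)$ with $a=c$. Using (6.5) with $j$ large, we find $d_1>0$ such that
$$\|1_{\{d<d_1\}}d^{-n}\zeta U\|_{(1/2)}\le C\|d^{1-n}\zeta U\|_{(1/2)}+C_n.$$
Here $C$ is independent of $n$ and $\tau$. The term $C_n$ comes from derivatives of $\zeta$ and is independent of $\tau$. All the norms are finite.

Choose $0<d_0<\min(d_1,v)$ with $Cd_0\le\frac12$, and absorb the region $d<d_0$ into the left side. This gives
$$\|1_{\{d<d_0\}}d^{-n}\zeta U\|_{(1/2)}\le Cd_0^{-n}(\log\tau)^{1/2}+2C_n.$$
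Let $\tau\to\infty$ and then $n\to\infty$. We obtain
$$\lim_{\tau\to\infty}\frac1{\log\tau}\int_1^\tau\!\!\int_{d<d_0/2}t^{-3}|U|^2\,dx\,dt=0.$$
So there are $\ell_j$ such that the same double integral, taken over $\ell_j/j\le t\le j\ell_j$, tends to zero. Any limit of $U^{\ell_j}$ belongs to $\mathcal K$ and is supported in $\{|x|\le(v-d_0/2)t\}$. This contradicts the minimality of $v$. ∎

## 7. Proofs of Theorems 2 and 3

Propositions 7, 8 and 11 show that, under (P),
$$\Lambda(E)<\infty\qquad\text{for every }E. \tag{7.1}$$

*Proof of Theorem 3.* Let $\Omega$ be a ball with the given constant medium. Frames at the centre and at a boundary point produce the two model domains. By Lemma 6(a) and (7.1), a maximal model solution of energy $E$ has $S$ norm at most $\Lambda(E+1)$. So it is global, and $N(u)\in L^1(\mathbb R;L^2)$. Duhamel's formula gives scattering. ∎

*Proof of Theorem 2.* Write (1.1) as
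$$\rho u_{tt}+Lu+\gamma N(u)=R,\qquad R=b-\alpha u_t+k_0u-g(u).$$
The local theory applies to this equation too. Since $f(u)\in L^1_{\rm loc}L^2$, the total energy
$$\mathscr E=\int\big(\tfrac12\rho|u_t|^2+\tfrac12\sigma(u):\nabla u+F(u)-b\cdot u\big)$$
satisfies $\mathscr E'=-\alpha\|u_t\|_2^2$. By (1.2), throughout the forward lifespan,
$$\|\vec u(t)\|_{\mathcal H}^2+\alpha\int_0^t\|u_t\|_2^2\le C_r. \tag{7.2}$$

Fix $t_0$. Let $u^0$ solve the equation with $R=0$ and the same data at $t_0$. By (7.1) if $\gamma=1$, and by Theorem 1 if $\gamma=0$, we have $\|u^0\|_{S([t_0,t_0+1])}\le M_r$. On any interval $I=[t_0,t_0+\tau]$ with $\|u\|_{S(I)}\le M_r+2$,
$$\|R\|_{L^1(I;L^2)}\le C_r\big(\tau+\tau^{1-p/5}\big).$$
For $\tau\le\tau_r$, stability improves the bound to $\|u\|_{S(I)}\le M_r+1$. By continuity, the solution exists and obeys this bound on $[t_0,t_0+\tau_r]$. Iteration gives global existence and the uniform bound.

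For the Lipschitz estimate, apply Theorem 1 to the difference of two solutions. Each unit interval splits into $O_r(1)$ short intervals on which both $S$ norms are small, and on those the nonlinear term is absorbed. ∎

## 8. Proof of Theorem 4

For small $\epsilon>0$, condition (1.2) shows that $\Upsilon=\mathscr E+\epsilon\int\rho u\cdot u_t$ satisfies
$$\Upsilon'\le-c_1\|\vec u\|_{\mathcal H}^2+C,\qquad c_1\|\vec u\|_{\mathcal H}^2-C\le\Upsilon\le C(1+\|\vec u\|_{\mathcal H})^6,$$
with $c_1>0$. So there is a common absorbing ball in $\mathcal H$, with uniform entrance times. The main task is to find an exponentially attracting ball in $\mathcal H^1$. As in [Z, KSZ], we exploit the dissipation integral in (7.2).

**Lemma 14.** Given $r,\epsilon>0$, there is $M\ge1$ with the following property. If $\|\vec u(0)\|_{\mathcal H}\le r$, then for all but at most $M$ integers $j\ge0$,
$$\|u1_{\{|u|>M\}}\|_{S([j,j+1])}\le\epsilon,\qquad\operatorname{dist}_{\mathcal H}\big(\vec u(j),\{\|\cdot\|_{\mathcal H^1}\le M\}\big)\le\epsilon.$$

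*Proof.* Otherwise (7.2) gives time translates $u_n$ that violate one of the two bounds on $[0,1]$ with $M=n$, and satisfy $\int_0^1\|\partial_tu_n\|_2^2\to0$. We obtain a contradiction by showing that a subsequence converges uniformly in $\mathcal H$ and in $S([0,1])$.

We may assume that the media converge, and that $u_n\to u_*$ in $C([0,1];L^q)$ for all $q<6$. The limit is a stationary solution. Test the equation with $\zeta(t)u_n$, where $0\le\zeta\in C_c^\infty(0,1)$, and test the stationary equation with $u_*$. Since $p+1<6$,
$$\int\zeta\big(Q(u_n)+\gamma\|u_n\|_6^6\big)\,dt\to\int\zeta\big(Q(u_*)+\gamma\|u_*\|_6^6\big)\,dt.$$
Both terms are weakly lower semicontinuous, so each converges. Thus $\vec u_n(t_0)\to(u_*,0)$ strongly for some $t_0$, along a subsequence.

By the energy identity, the total energies converge uniformly on $[0,1]$. Lower semicontinuity then gives uniform strong convergence in $\mathcal H$. The $S_1$ norms are bounded by Theorems 1 and 2, so (2.2) gives convergence in $S$. ∎

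**A linear estimate.** Put $\mathcal Pz=\rho z_{tt}+\alpha z_t+Lz$ and
$$[z]_j=\|\vec z\|_{L^\infty([j,j+1];\mathcal H)}+\|z\|_{S([j,j+1])}.$$
The damped linear semigroup decays exponentially. With Theorem 1, this gives some $\beta>0$ such that
$$[z]_j\lesssim e^{-2\beta j}\|\vec z(0)\|_{\mathcal H}+\sum_{i\le j}e^{-2\beta(j-i)}\|\mathcal Pz\|_{L^1([i,i+1];L^2)}.$$
Hence there is $\epsilon_0>0$ with the following property. Suppose that $|\mathcal Pz|\le\omega^4|z|+|G|$. Suppose also that $\|\omega\|_{S([j,j+1])}$ is at most $B$ for all $j$, and at most $\epsilon_0$ for all but $B$ values of $j$. Then
$$[z]_j\le C_B\big(e^{-\beta j}\|\vec z(0)\|_{\mathcal H}+\|G\|_{L^\infty L^2}\big). \tag{8.1}$$
Indeed, the potential is absorbed on each run of good intervals, and each exceptional interval costs a bounded factor after subdivision. The same argument applies on a finite time interval.

**Exponential attraction to a ball of $\mathcal H^1$.** Let $\|\vec u(0)\|_{\mathcal H}\le r$. Take $M$ from Lemma 14 with $\epsilon\ll\epsilon_0$. Using a cutoff, split
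$$f(u)-k_0u=f_0(u)+f_1(u),$$
where $f_1$ has compact support, $f_0=0$ for $|u|\le2M$, and $|Df_0(u)|\le C|u|^4$ with $C$ independent of $M$. Then
$$|Df_0(u-sv)|\le C\big(|u|1_{\{|u|>M\}}+|v|\big)^4\qquad(0\le s\le1). \tag{8.2}$$

Apply Lemma 14 again with a much smaller $\epsilon'$, depending on $M$. We obtain a bounded time $j_0$ and a datum $\psi$, bounded in $\mathcal H^1$, with $\|\vec u(j_0)-\psi\|_{\mathcal H}\le\epsilon'$. Let $w$ solve
$$\mathcal Pw+f_0(w)=b-f_1(u),\qquad\vec w(j_0)=\psi.$$
After subtracting $L^{-1}b$, contraction in $\mathcal H^1$ gives a local solution. It continues while its $\mathcal H^1$ norm stays bounded.

The difference $v=u-w$ satisfies $\mathcal Pv=f_0(u-v)-f_0(u)$. By (8.1), (8.2) and a continuity argument,
$$[v]_j\le C\epsilon'e^{-\beta(j-j_0)}$$
as long as $w$ exists. Next,
$$\mathcal Pw_t=-Df_0(w)w_t-Df_1(u)u_t,$$
so (8.1) and (8.2) give $[w_t]_j\le C$. Thus $w$ is bounded in $W^{1,5}([j,j+1];L^{10})$, and hence $f_0(w)$ is bounded in $L^\infty L^2$. The equation now bounds $Lw$ in $L^\infty L^2$. So $w$ is global and uniformly bounded in $\mathcal H^1$.

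Taking $r$ to be the radius of the absorbing ball, we conclude that a fixed ball of $\mathcal H^1$ attracts bounded subsets of $\mathcal H$ exponentially.

If $\vec u(0)\in\mathcal H^1$, the same argument with $w=u$ gives
$$[u_t]_j\le C_r\big(e^{-\beta j}\|(u_t,u_{tt})(0)\|_{\mathcal H}+1\big).$$
Hence bounded subsets of $\mathcal H^1$ have bounded orbits in $\mathcal H^1$. Restarting in the absorbing ball of $\mathcal H$, we see that these orbits eventually lie in a fixed ball of $\mathcal H^1$. Let $\mathcal B$ be a closed ball of $\mathcal H^1$ that is both absorbing in $\mathcal H^1$ and exponentially attracting in $\mathcal H$, for every $\delta$.

**Construction of $\mathcal E_\delta$.** The remainder follows the scheme of [BMS, §6]. We use this form of [FGMZ, Theorem 3.1].

> Let $H_1$ embed compactly in a Banach space $H_0$, and let $\mathcal B\subset H_0$ be closed and bounded. Let $T_\epsilon:\mathcal B\to\mathcal B$, $0\le\epsilon\le1$, each be the sum of a $\frac14$-contraction in $H_0$ and a map that is uniformly Lipschitz from $H_0$ to $H_1$. Suppose $\|T_\epsilon^nx-T_0^nx\|_{H_0}\le C^n\epsilon$ on $\mathcal B$. Then the $T_\epsilon$ have exponential attractors with uniform dimension and attraction bounds, whose Hausdorff distance from the one at $\epsilon=0$ is $O(\epsilon^\theta)$ for some $\theta>0$.

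Choose $t_*$ so large that $\Theta_\delta(t_*)\mathcal B\subset\mathcal B$ and the linear semigroup of $\mathcal P$ has norm at most $\frac14$ at time $t_*$.

Orbits from $\mathcal B$ are bounded in $H^2\subset L^\infty\cap W^{1,3}$. For two such orbits,
$$\|f(u)-f(\tilde u)\|_{H_0^1}\lesssim\|u-\tilde u\|_{H_0^1}.$$
So the Duhamel part of $\Theta_\delta(t_*)$ is uniformly Lipschitz from $\mathcal H$ to $\mathcal H^1$ on $\mathcal B$.

By interpolation, $\|m_\delta-m_0\|_{C^1}\lesssim\delta^{1/2}$. An orbit of $\Theta_0$ from $\mathcal B$ therefore solves the $\delta$-equation with an error $O(\delta^{1/2})$ in $L^\infty L^2$. Gronwall's inequality gives
$$\|\Theta_\delta(t)x-\Theta_0(t)x\|_{\mathcal H}\le Ce^{Ct}\delta^{1/2}\qquad(x\in\mathcal B). \tag{8.3}$$
The quoted theorem applies with $\epsilon=\delta^{1/2}$. It yields exponential attractors $\mathcal D_\delta\subset\mathcal B$ for the maps $\Theta_\delta(t_*)$. Set
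$$\mathcal E_\delta=\bigcup_{0\le t\le t_*}\Theta_\delta(t)\mathcal D_\delta.$$

The map $(t,x)\mapsto\Theta_\delta(t)x$ is uniformly Lipschitz on $[0,t_*]\times\mathcal B$ in the metric of $\mathcal H$. Hence $\mathcal E_\delta$ is compact, is positively invariant, has property 1, and attracts $\mathcal B$ exponentially. Property 3 follows from the discrete estimate and (8.3).

For property 2, let $x$ lie in a bounded subset of $\mathcal H$. At time $st$, approximate its orbit by a point of $\mathcal B$, with exponentially small error. Then evolve for the remaining time $(1-s)t$. By Theorem 2, after entrance into the absorbing ball the distance to $\mathcal E_\delta$ is at most
$$C_B\big(e^{C(1-s)t-\beta st}+e^{-\beta'(1-s)t}\big),$$
where $C$ and $\beta'>0$ do not depend on the bounded set. Choosing $s<1$ close to $1$ proves property 2.

A continuous semigroup with a compact attracting set has a global attractor contained in that set. This gives the last assertion. ∎
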